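\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\subjclass[2020]{Primary 11G25, 12H10, 03C60. Secondary 14G15, 14Q20.}
\keywords{twisted Lang--Weil estimate, Frobenius automorphism, difference equation, B\'ezout theorem, ACFA}
\title{Explicit twisted Lang--Weil estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\Af}{\mathbb{A}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}

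\begin{abstract}
Hrushovski's twisted Lang--Weil estimate for a correspondence of dimension $d$ and degree $E$ holds with the error term $2E^2q^{d-1/2}+25dE^5q^{d-1}$. The proof rests on the classical geometry of curves and surfaces. Arbitrary systems of difference equations obey B\'ezout and Lang--Weil estimates with singly exponential constants.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}

The model theory of finite fields is built on the Lang--Weil estimate \cite{LW}. For fields with powers of Frobenius, the corresponding foundation is the \emph{twisted Lang--Weil estimate} of Hrushovski \cite{Hr}. Let $k$ be an algebraically closed field of characteristic $p$, let $q$ be a power of $p$, and let $\varphi_q(x)=x^q$. Suppose that $X\subseteq\Af^n$ and $C\subseteq X\times X^{\varphi_q}$ are irreducible of dimension $d$, and that $C$ dominates both factors. The estimate says that $C$ meets the graph of $\varphi_q$ in
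$$
\frac{\delta}{\iota}\,q^d+O(q^{d-1/2})
$$
isolated points, where $\delta$ is the degree of the first projection and $\iota$ is the inseparable degree of the second. It implies that the theory ACFA of existentially closed difference fields (\cite{Mac}, \cite{CH}) is the limit theory of Frobenius automorphisms.

Further proofs were given by Varshavsky \cite{Var}, for the existence of points, and by Shuddhodan and Varshavsky \cite{SV}, for the estimate; see the survey \cite{RK}. All these proofs use de Jong's alterations and Deligne's purity theorem, and none of them displays the constant in the error term.

That constant decides how large $q$ has to be in applications. In particular, the procedure of Toma\v si\'c \cite{Tom} for fields with Frobenius depends on the assertion of \cite{Hr} that a primitive recursive bound exists. For the classical estimate, in which $C$ is the diagonal, constants polynomial in the degree are known (see \cite{CM}), and the case $d=1$ is covered by Weil's theory of correspondences on curves. We know of no explicit constant for general correspondences of dimension $d\geq2$.

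Our main result (Theorem~\ref{main}) is that
\begin{quote}
for every $q$, the error in the twisted Lang--Weil estimate is at most
$$
2E^2q^{d-1/2}+25\,d\,E^5q^{d-1},\qquad E=\deg C.
$$
\end{quote}
The leading coefficient is optimal up to an absolute factor, already for the diagonal. A point exists as soon as $q>50dE^6$ (Corollary~\ref{axiomH}).

We do not use Hrushovski's theorem, so we obtain a new proof of it. This proof needs neither \'etale cohomology nor alterations nor difference algebra. Its deepest ingredients are resolution of singularities and the Hodge index theorem for surfaces.

\subsection{The auxiliary curve}

Lang and Weil slice $X$ into curves defined over $\F_q$. A general correspondence respects no such slicing, so we proceed differently. Generically, the equation $y=\varphi_q(x)$ imposes $d$ conditions on a point $(x,y)$ of $C$. We impose only $d-1$ of them: viewing $X^{\varphi_q}$ as a hypersurface, we ask that $y$ and $\varphi_q(x)$ lie in a common plane through a fixed line. This defines a curve $T$ in $C$, of degree $O(q^{d-1})$.

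Over the function field of $T$, the points $\varphi_q(x)$ and $y$ lie on one plane curve. The first has height of order $q^d$, whereas the second point and the plane curve have height $O(q^{d-1})$. The Hodge index theorem then determines the number of places at which the two points meet, up to the geometric mean $O(q^{d-1/2})$ of these heights. This step is modelled on the Mattuck--Tate--Grothendieck proof of Weil's theorem \cite{Gr} and on Mumford's height inequality \cite{Mum}.

It remains to show that few of the intersections occur on the boundary, which is the chief difficulty in \cite{Hr} and \cite{SV}. Since Frobenius has zero differential, the Jacobian determinant of our equations has degree bounded independently of $q$. Hensel's lemma bounds each boundary multiplicity in terms of the vanishing order of this determinant, so the total is $O(\deg T)$.

\subsection{Arbitrary systems}

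Following \cite{Tom}, we call a correspondence \emph{H-direct} if it is irreducible and dominates a variety and its conjugate. The solutions of any system of difference equations lie on finitely many H-direct correspondences. The bound of Hrushovski \cite[Proposition~2.2.1]{HrMM} for this decomposition, which is the one used in \cite{Tom}, is doubly exponential in the dimension. Our second result (Theorem~\ref{decomp}) is that
\begin{quote}
a first-order system of degree $e$ in $n$ unknowns has an H-direct decomposition of total degree $(2e)^{O(n^{11})}$, in every characteristic.
\end{quote}
This gives a singly exponential B\'ezout theorem for difference equations. The analogous improvement for differential equations is due to Binyamini \cite{Bin}. Together, our two results give a singly exponential Lang--Weil estimate for arbitrary systems (Theorem~\ref{systems}).

\subsection{Organisation of the paper}

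Section~\ref{s:prelim} collects the classical geometry we need. Section~\ref{s:lw} proves the twisted Lang--Weil estimate. Section~\ref{s:decomp}, which is independent of Section~\ref{s:lw}, treats H-direct decompositions. Section~\ref{s:appl} draws the consequences for fields with powers of Frobenius.

\section{Degrees, heights and plane curves}\label{s:prelim}

Throughout, $k$ is an algebraically closed field.

\subsection{Degrees and correspondences}

The \emph{degree} of a closed subset of $\Af^m$ is the sum of the degrees of the projective closures of all its irreducible components.

\begin{fact}[{\cite{Hei}, \cite[\S8.4, \S12.3]{Ful}}]\label{bezout}
Let $Y,Z\subseteq\Af^m$ be closed and let $t\geq1$.
\begin{enumerate}
\item We have $\deg(Y\cap Z)\leq\deg Y\deg Z$. If $\dim Y\leq r$ and $Z$ is cut out of $Y$ by polynomials of degree at most $t$, then $\sum t^{\dim Z'}\deg Z'\leq t^r\deg Y$, where $Z'$ ranges over the components of $Z$.
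\item Let $Y$ be irreducible. The closure of its image under a polynomial map of degree at most $t$ has degree at most $t^{\dim Y}\deg Y$. A dominant affine-linear map $Y\to\Af^{\dim Y}$ has degree at most $\deg Y$. If $Y\neq\Af^m$, then $Y$ lies on a hypersurface of degree at most $\deg Y$.
\item For polynomials $h_1,\dots,h_s$ of degree at most $t$, there are at most $(1+st)^m$ sets of the form $\{i:h_i(a)=0\}$ with $a\in k^m$.
\end{enumerate}
\end{fact}

\begin{definition}
Let $\sigma$ be an automorphism of $k$, and write $X^\sigma$ for the conjugate of a closed set $X$. Let $W\subseteq\Af^n\times\Af^n$ be closed.
\begin{enumerate}
\item A \emph{solution} of $W$ is a point of $W$ of the form $(a,\sigma a)$. Its coordinates lie in $k$ unless a difference field extension of $(k,\sigma)$ is specified.
\item We call $W$ \emph{H-direct with base $X$} if it is irreducible and the closures of its two projections are $X$ and $X^\sigma$.
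\end{enumerate}
\end{definition}

\begin{remark}\label{trivial}
For $\sigma=\varphi_q$, the solutions of $W$ form a closed set, and we call its isolated points \emph{isolated solutions}. By \ref{bezout}(1), a closed subset $Z\subseteq W$ of dimension at most $r$ contains at most $q^r\deg Z$ isolated solutions of $W$.
\end{remark}

\subsection{Hensel's lemma}

\begin{fact}[{\cite[III, \S4.5]{Bou}}]\label{hensel}
Let $v$ be the valuation of $k[[\tau]]$, and let $\Psi$ be a system of $r$ polynomials in $r$ variables over $k[[\tau]]$. Suppose that its Jacobian determinant at $0$ has valuation $\kappa$, and that $v(\Psi(0))\geq\mu>2\kappa$. Then $\Psi(\xi)=0$ for some $\xi\in k[[\tau]]^r$ with $v(\xi)\geq\mu-\kappa$.
\end{fact}

Here and below, the valuation of a vector is the least valuation of an entry.

\subsection{Plane sections}

The following form of Bertini's theorem is proved by the method of Kaltofen \cite{Kal}.

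\begin{lemma}\label{bertini}
Let $f\in k[Z,Y_1,\dots,Y_d]$ be irreducible of total degree $D$ and monic of degree $D$ in $Z$. Suppose that $f(Z,0)$ has a simple root. There is a non-zero $R\in k[Y_1,\dots,Y_d]$ of degree at most $(D^4-D^2)/2$ such that, for every field $K\supseteq k$ and every $\eta\in K^d$ with $R(\eta)\neq0$, the polynomial $f(z,u\eta)$ is irreducible in $K[u,z]$.
\end{lemma}

\begin{proof}
Lift the simple root to $\psi\in k[[Y]]$ with $f(\psi(Y),Y)=0$. Consider the linear map which sends a polynomial $G(u,z)$ of degree at most $D-1$ to
$$
G(u,\psi(u\eta))\bmod u^{D(D-1)+1}.
$$
Its matrix has $D(D+1)/2$ columns, and its entries are polynomials in $\eta$ of degree at most $D(D-1)$.

First take $K=k(Y)$ and $\eta=Y$. The substitution $Y\mapsto uY$ is an automorphism of $k(u,Y)$, so $f(z,uY)$ is irreducible in $k(u,Y)[z]$. Being monic in $z$, it is irreducible in $K[u,z]$. It is therefore coprime to every non-zero $G$, and B\'ezout's theorem in the plane shows that the linear map is injective. Let $R$ be a non-zero maximal minor of the matrix.

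If $R(\eta)\neq0$, the map is injective for $\eta$. In a non-trivial factorisation of $f(z,u\eta)$, one of the factors would vanish at $z=\psi(u\eta)$ and so would lie in the kernel.
\end{proof}

\subsection{Two points on a plane curve}

\begin{notation}
Let $T$ be a smooth connected projective curve over $k$, with function field $K$. Write $v_P$ for the order of vanishing at a place $P\in T(k)$. The \emph{height} of a non-zero vector $a$ over $K$ is $h(a)=-\sum_Pv_P(a)$. It depends only on the projective point defined by $a$, and it is non-negative. The height of a polynomial is that of its vector of coefficients. For distinct $a,b\in\Pj^2(K)$, put
$$
\lambda_P(a,b)=v_P(a\wedge b)-v_P(a)-v_P(b).
$$
This is the largest $j$ such that the morphisms $a,b:T\to\Pj^2$ agree modulo $\m_P^j$.
\end{notation}

\begin{proposition}\label{hodge}
Let $F$ be an irreducible ternary form of degree $D$ over $K$, and let $a\neq b$ be $K$-rational points of the curve $F=0$ at which it is smooth. There are integers $0\leq i_P\leq\lambda_P(a,b)$ such that
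$$
\Bigl|\sum_Pi_P-\frac{h(a)+h(b)}{D}+\frac{h(F)}{D^2}\Bigr|^2\leq\bigl(Dh(a)+h(F)\bigr)\bigl(Dh(b)+h(F)\bigr).
$$
Moreover, $i_P=\lambda_P(a,b)$ whenever the reduction of the curve at $P$ is smooth at the reduction of $b$.
\end{proposition}

\begin{proof}
Let $S\subseteq\Pj^2\times T$ be the closure of the curve. Write $H$ for the pullback of a line and $\Phi$ for a fibre over $T$, on any of the varieties below. Then $S$ is an integral divisor of numerical class $DH+h(F)\Phi$. Let $\rho:\tilde S\to S$ be the minimal resolution of the normalisation of $S$ \cite{Lip}. On $\tilde S$ we have $H^2=h(F)$ and $H\cdot\Phi=D$.

The points $a,b$ define sections $A,B$ of $\tilde S\to T$, with $A\cdot H=h(a)$ and $B\cdot H=h(b)$. Let $i_P$ be their intersection multiplicity above $P$, that is, the largest $j$ such that the two sections agree modulo $\m_P^j$. Then $i_P\leq\lambda_P(a,b)$. The last assertion holds because $\rho$ is an isomorphism over the smooth locus of $S$.

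The surface $S$ is Gorenstein. Consider the divisor $\Delta=\rho^*K_S-K_{\tilde S}$, supported over the singular locus of $S$. Its direct image on the normalisation is the conductor, which is effective. By minimality, $-\Delta\cdot\Gamma=K_{\tilde S}\cdot\Gamma\geq0$ for every exceptional curve $\Gamma$. The intersection matrix of the exceptional curves is negative definite, so $\Delta$ is effective (the negativity lemma, \cite[Lemma~3.39]{KM}). Since $a$ is a smooth point, $A$ is not a component of $\Delta$. Adjunction for $A$ and for $S$ now gives
$$
-A^2=K_{\tilde S}\cdot A-\deg K_T\leq\rho^*K_S\cdot A-\deg K_T=(D-3)h(a)+h(F).
$$
Put $A_0=A-H/D$ and $B_0=B-H/D$. Then
$$
-A_0^2=-A^2+\frac{2h(a)}{D}-\frac{h(F)}{D^2}\leq Dh(a)+h(F),
$$
and similarly $-B_0^2\leq Dh(b)+h(F)$.

Both $A_0$ and $B_0$ are orthogonal to $\Phi$, which is a non-zero class of square zero. By the Hodge index theorem \cite[V.1.9]{Har}, the intersection form is negative semi-definite on $\Phi^\perp$. Hence $(A_0\cdot B_0)^2\leq A_0^2B_0^2$, and expanding $A_0\cdot B_0$ gives the result.
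\end{proof}

\section{The twisted Lang--Weil estimate}\label{s:lw}

In this section, $k$ has characteristic $p$, and $q>1$ is a power of $p$.

\subsection{Statement and reduction to the separable case}

\begin{theorem}\label{main}
Let $C\subseteq\Af^n\times\Af^n$ be H-direct for $\varphi_q$ with base $X$, and suppose that $\dim C=\dim X=d\geq1$. Write
$$
D=\deg X,\quad E=\deg C,\quad\delta=[k(C):k(X)],\quad\iota=[k(C):k(X^{\varphi_q})]_{\rm insep}.
$$
The number $N$ of isolated solutions of $C$ satisfies
\begin{align*}
\Bigl|N-\frac{\delta}{\iota}q^d\Bigr|
&\leq2\iota^{1/2}DE\,q^{d-1/2}+\iota E(D^4+24d\iota E)\,q^{d-1}\\
&\leq2E^2q^{d-1/2}+25dE^5q^{d-1}.
\end{align*}
\end{theorem}

Composing either projection of $C$ with a general linear map to $\Af^d$, we see from \ref{bezout}(2) that
\begin{equation}\label{degs}
\delta D\leq E\quad\text{and}\quad\iota D\leq E.
\end{equation}
This gives the second inequality. We shall deduce the first from the following case.

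\begin{proposition}\label{sep}
Let $C,X,d,D,\delta,N$ be as above, with $\iota=1$ and $\deg C\leq E$. Let $e\geq D$ be an integer with the following property: any $d+1$ functions on $C$, each of them affine-linear in the coordinates of one of the two factors, satisfy a non-zero polynomial relation of degree at most $e$. Then
$$
|N-\delta q^d|\leq2DE\,q^{d-1/2}+E(D^4+24de)\,q^{d-1}.
$$
\end{proposition}

\begin{proof}[Proof of \ref{main}, assuming \ref{sep}]
By \ref{trivial} and \eqref{degs}, both $N$ and $\delta q^d/\iota$ lie between $0$ and $Eq^d$. This settles the case $q\leq\iota$. Suppose $q>\iota$, and let
$$
C'=\{(a,b):(a,\varphi_\iota(b))\in C\}.
$$
The natural map $C'\to C$ is a homeomorphism. The set $C'$ is H-direct for $\varphi_{q/\iota}$ with base $X$, and its solutions correspond to those of $C$.

Let $L=k(X^{\varphi_q})$, and let $L_s$ be its separable closure in $k(C)$. We have $L_s\subseteq k(C)\subseteq L_s^{1/\iota}=L_sL^{1/\iota}$, so $k(C')=k(C)L^{1/\iota}=L_s^{1/\iota}$. This field is separable over $L^{1/\iota}$ and has degree $\iota^{d-1}$ over $k(C)$. Thus the second projection of $C'$ is separable, and the first has degree $\delta\iota^{d-1}$.

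Now $C'$ is the image of the conjugate of $C$ by $\varphi_\iota^{-1}$ under $(a,b)\mapsto(\varphi_\iota(a),b)$, so $\deg C'\leq\iota^dE$. By \ref{bezout}(2), any $d+1$ affine-linear functions on $C$ satisfy a relation of degree at most $E$. The $\iota$-th power of an affine-linear function of $b$ is affine-linear in $\varphi_\iota(b)$, so we may take $e=\iota E$ for $C'$. Apply \ref{sep} to $C'$, with $q/\iota$ and $\iota^dE$ in place of $q$ and $E$.
\end{proof}

The rest of this section proves \ref{sep}. The trivial bound $Eq^d$ suffices if $q<2d$, so we assume $q\geq2d$. Put
\begin{equation}\label{Mt}
M=E(q+1)^{d-1}\leq2Eq^{d-1},\qquad t=(d+2)(e-1)+1.
\end{equation}

\subsection{Choice of coordinates}

Adding a zero coordinate if necessary, assume $n>d$. A general linear map $\ell:\Af^n\to\Af^{d+1}$ is finite on $X$ and maps $X$ birationally onto a hypersurface $\bar f(x_0,\dots,x_d)=0$. Here $\bar f$ has total degree $D$ and is monic and separable of degree $D$ in $x_0$. On the second factor we use the conjugate of $\ell$ by $\varphi_q$, with coordinates $y_0,\dots,y_d$. Writing $f$ for the conjugate of $\bar f$, we have on $C$
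$$
f(y_0,\dots,y_d)=0\quad\text{and}\quad f(x_0^q,\dots,x_d^q)=0.
$$
We write $\partial_0$ for differentiation in the variable of index $0$.

Since $\iota=1$, the functions $y_1,\dots,y_d$ form a separating transcendence basis of $k(C)$. List the remaining coordinates $x_0,\dots,x_d,y_0$ as $z_1,\dots,z_{d+2}$, and let $G_j(y_1,\dots,y_d,z_j)=0$ be the irreducible relation satisfied by $z_j$. Thus $\deg G_j\leq e$, and $G_{d+2}=f$. The polynomial
$$
J=\prod_{j=1}^{d+2}\frac{\partial G_j}{\partial z_j}
$$
has degree at most $t-1$ and does not vanish identically on $C$. Neither does $y_d-x_d^q$, because its differential is $dy_d$.

Translating $x_i$ by a constant, and $y_i$ by the $q$-th power of that constant, changes neither of these two functions on $C$. After a general translation we may therefore assume the following.
\begin{enumerate}
\item[(a)] The polynomial $f(Z,0,\dots,0)$ has distinct roots.
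\item[(b)] On the image of $C$ in $\Af^{2d+2}$, the map $(x_1,\dots,x_d)$ is finite and flat of degree $\delta D$ over a neighbourhood of $0\in\Af^d$, and $y_dJ$ has no zero on the fibre over $0$.
\end{enumerate}

Let $N_0$ be the number of isolated solutions of $C$ at which $y_dJ=0$. By \ref{trivial},
\begin{equation}\label{N0}
N_0\leq tM.
\end{equation}
The other solutions correspond bijectively to the solutions of the image of $C$ at which $y_dJ\neq0$. Indeed, at such a solution $\partial_0\bar f(x)^q=\partial_0f(y)\neq0$, and a finite birational map is an isomorphism over the smooth locus of its target.

From now on, $C$ denotes this image. It has the same function field, and degree at most $E$. Put
$$
U=\{c\in C:y_d(c)J(c)\neq0\}.
$$
Where $J\neq0$, the equations $G_j=0$ define a scheme \'etale over the affine space with coordinates $y_1,\dots,y_d$, and $C$ is a component of that scheme. Hence $U$ is smooth, and $dy_1,\dots,dy_d$ is a basis of each of its cotangent spaces.

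Consider the system of $2d+2$ equations in $2d+2$ unknowns
\begin{equation}\label{square}
G_j=0\quad(1\leq j\leq d+2),\qquad y_i-x_i^q=0\quad(1\leq i\leq d).
\end{equation}
Since $q=0$ in $k$, its Jacobian determinant is $\pm J$. In particular, the solutions in $U$ are finite in number and isolated, and there are $N-N_0$ of them.

\subsection{The auxiliary curve}

Let $s=x_d^q/y_d$, a regular function on $U$. Let $V$ be the closed subscheme of $U$ defined by
\begin{equation}\label{curve}
x_i^q=sy_i\qquad(1\leq i\leq d).
\end{equation}
The last of these equations holds identically.

\begin{lemma}\label{reduced}
The scheme $V$ is reduced of pure dimension one. The map $s:V\to\Af^1$ is \'etale wherever $s\neq0$, and the scheme $V\cap\{s=0\}$ is finite of length $\delta Dq^d$.
\end{lemma}

\begin{proof}
We have $ds=-s\,dy_d/y_d$ and $d(x_i^q-sy_i)=-s\,dy_i-y_i\,ds$ for $i<d$. Where $s\neq0$, these $d$ forms are a basis of the cotangent space of $U$, which proves \'etaleness. The scheme $V\cap\{s=0\}$ is defined in $U$ by $x_1^q,\dots,x_d^q$, so it has length $\delta Dq^d$ by (b). Thus $\dim V\leq1$. Since $V$ is defined by $d-1$ equations, it is a local complete intersection of pure dimension one. It is generically reduced, and hence reduced.
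\end{proof}

Let $T$ be the disjoint union of the smooth projective models of the components of $V$. The function $s$ is non-constant on each of them. Degrees of functions on $T$ will be summed over the components. For a place $P$ of $T$, put
$$
w_P=\max_{0\leq i\leq d}\{0,-v_P(x_i),-v_P(y_i)\},\qquad\kappa_P=v_P(y_dJ)+tw_P\geq0.
$$
We call $P$ \emph{interior} if it is centred at a point of $U$, that is, if $w_P=\kappa_P=0$. The other places are \emph{boundary} places.

The sum of the $w_P$ is the degree of the closure of $V$. The components of this closure are components of the set cut out of $C$ by the polynomials $x_i^qy_d-x_d^qy_i$, which have degree $q+1$. So \ref{bezout}(1) gives
\begin{equation}\label{sums}
\sum_Pw_P\leq M,\qquad\sum_P\kappa_P=t\sum_Pw_P\leq tM.
\end{equation}

\begin{lemma}\label{degree-s}
We have $\delta Dq^d\leq\deg s\leq\delta Dq^d+M$.
\end{lemma}

\begin{proof}
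By \ref{reduced}, the zeros of $s$ at interior places have total multiplicity $\delta Dq^d$. By (b), a place at which $x_1,\dots,x_d$ all vanish is interior. At a boundary place $P$, we therefore have $v_P(x_i)\leq0$ for some $i\geq1$, and then $v_P(s)\leq-v_P(y_i)\leq w_P$ by \eqref{curve}. Now use \eqref{sums}.
\end{proof}

\subsection{The boundary}

\begin{lemma}\label{boundary}
At a boundary place $P$, we have $v_P(s-1)\leq2\kappa_P+w_P$.
\end{lemma}

\begin{proof}
We drop the subscript $P$. Suppose that $v(s-1)>2\kappa+w$. We shall show that $P$ is interior. Identify the completion at $P$ with $k((\tau))$, and let $c\in k((\tau))^{2d+2}$ be the tuple of coordinate functions.

Substitute $c+\xi$ into \eqref{square}, and multiply the first $d+2$ equations by $\tau^{(e-1)w}$. We obtain the system $\Psi(\xi)$ consisting of
$$
\tau^{(e-1)w}G_j(c+\xi)\qquad\text{and}\qquad(1-s)y_i+\xi_{y_i}-\xi_{x_i}^q.
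$$
The polynomial $G_j(c+\xi)$ has no constant term, and its other coefficients are polynomials in $c$ of degree at most $e-1$. Also $v((1-s)y_i)>2\kappa$. Hence $\Psi$ has coefficients in $k[[\tau]]$, and $v(\Psi(0))>2\kappa$.

The Jacobian determinant of $\Psi$ is $\pm\tau^{(t-1)w}J(c+\xi)$. Let $\kappa'\geq0$ be its valuation at $\xi=0$. Then $\kappa=\kappa'+v(y_d)+w$, so $\kappa\geq\kappa'$ and $\kappa\geq v(y_d)$. By \ref{hensel}, $\Psi$ has a zero $\xi$ with $v(\xi)>\kappa$. Consequently
$$
v(J(c+\xi))=v(J(c))<\infty,\qquad v(y_d(c+\xi))=v(y_d(c))<\infty.
$$
Thus $c+\xi$ is a non-singular zero of the square system \eqref{square}, which is defined over $k$. Such a zero is algebraic over $k$, so $c+\xi\in k^{2d+2}$. It follows that $w=0$ and that the two displayed valuations are zero. Hence $P$ is interior.
\end{proof}

\subsection{Counting the solutions}

\begin{proof}[Proof of \ref{sep}]
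Take $R$ from \ref{bertini}, which applies by (a), and put
$$
Q=R(y_1,\dots,y_d)\,\partial_0\bar f(x_0,\dots,x_d).
$$
This polynomial has degree at most $D^4/2$ and does not vanish identically on $C$. Let $T''$ be the union of the components of $T$ on which $Q$ vanishes identically, and let $T'$ be the union of the others. Write $S'$ and $S''$ for the degrees of $s$ on $T'$ and $T''$.

The solutions in $U$ are the points of $V$ at which $s=1$ and $x_0^q=y_0$. By \ref{reduced}, each is the centre of exactly one place of $T$, and $s-1$ is a uniformiser there. Accordingly, we write
$$
N=N_0+N'+N'',
$$
where $N'$ and $N''$ count these places on $T'$ and on $T''$.

By \ref{bezout}(1) applied to $C\cap\{Q=0\}$, the image of $T''$ in $C$ has degree at most $\frac12D^4E(q+1)^{d-2}$. Since $\deg s\leq q\deg x_d+\deg y_d$ on each component, we obtain
\begin{equation}\label{exceptional}
N''\leq S''\leq\tfrac12D^4M.
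\end{equation}

Now let $K$ be the function field of a component of $T'$. Consider the plane curve over $K$ with equation
$$
F(u,z)=f(z,uy_1,\dots,uy_d)=0,
$$
which is irreducible of degree $D$ by \ref{bertini}. In homogeneous coordinates $(1:u:z)$, it contains the two distinct points
$$
a=(1:s:x_0^q),\qquad b=(1:1:y_0).
$$
It is smooth at both, because $\partial F/\partial z$ takes there the values $\partial_0\bar f(x)^q$ and $\partial_0f(y)$, which are non-zero since $Q$ and $J$ are. Let $i_P$ be the integers given by \ref{hodge}. Write $I$, $h_a$, $h_b$, $h_F$ for the sums of $\sum_Pi_P$, $h(a)$, $h(b)$, $h(F)$ over the components of $T'$.

\emph{The heights.} Let $\pi_P=\max\{0,-v_P(s)\}$. We have $f(x_0^q,sy_1,\dots,sy_d)=0$, where $f$ has total degree $D$ and is monic of degree $D$ in its first variable. Hence $-v_P(x_0^q)\leq\pi_P+w_P$, and so
\begin{equation}\label{local}
\pi_P\leq-v_P(a)\leq\pi_P+w_P,\qquad0\leq-v_P(b)\leq w_P.
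\end{equation}
The coefficients of $F$ are polynomials of degree at most $D$ in the $y_i$. Therefore \eqref{sums} yields
\begin{equation}\label{heights}
S'\leq h_a\leq S'+M,\qquad h_b\leq M,\qquad h_F\leq DM.
\end{equation}
By \ref{degree-s},
\begin{equation}\label{mainterm}
0\leq h_a+S''-\delta Dq^d\leq2M,
\end{equation}
and in particular $h_a\leq Eq^d+2M$. We sum \ref{hodge} over the components, using the Cauchy--Schwarz inequality. With \eqref{heights} and \eqref{Mt}, this gives
\begin{equation}\label{index}
\begin{aligned}
|I-h_a/D|&\leq M+D\sqrt{2M(Eq^d+3M)}\\
&\leq2DE\,q^{d-1/2}+(3D+1)M.
\end{aligned}
\end{equation}

\emph{The local terms.} At an interior place $P$, the function $s$ and all the coordinates are regular, so
$$
\lambda_P(a,b)=\min\{v_P(s-1),v_P(x_0^q-y_0)\}.
$$
This equals $1$ if $P$ is centred at a solution, and $0$ otherwise. The coefficients of $F$ are regular at $P$ and $\partial_0f(y)$ is a unit, so $i_P=\lambda_P(a,b)$. Thus the interior places contribute exactly $N'$ to $I$.

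At a boundary place, we use that $1-s$ is an entry of $a\wedge b$. By \eqref{local} and \ref{boundary},
$$
i_P\leq v_P(s-1)+\pi_P+2w_P=\max\{0,v_P(s-1)\}+2w_P\leq2\kappa_P+3w_P.
$$
By \eqref{sums},
\begin{equation}\label{bdry}
0\leq I-N'\leq(2t+3)M.
\end{equation}

\emph{Conclusion.} We have
$$
N-\delta q^d=N_0+(N'-I)+\Bigl(I-\frac{h_a}{D}\Bigr)+\frac{h_a+S''-\delta Dq^d}{D}+\Bigl(N''-\frac{S''}{D}\Bigr).
$$
The five terms are bounded by \eqref{N0}, \eqref{bdry}, \eqref{index}, \eqref{mainterm} and \eqref{exceptional}. Hence
$$
|N-\delta q^d|\leq2DE\,q^{d-1/2}+\bigl(3t+6+3D+\tfrac12D^4\bigr)M.
$$
Finally, $3t+6\leq9de$, $D\leq e$ and $M\leq2Eq^{d-1}$.
\end{proof}

\begin{remark}
Let $X$ be an affine Hermitian curve of degree $E=p^j+1$, and let $C$ be its diagonal. As $q$ runs through the powers of $p^{2j}$, we have $|N-q|\sim(E-1)(E-2)q^{1/2}$. So the coefficient $2E^2$ in \ref{main} cannot be lowered by more than an absolute factor.
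\end{remark}

\section{Decomposition into H-direct correspondences}\label{s:decomp}

In this section, $k$ has arbitrary characteristic.

The usual decomposition alternates between projecting and passing to irreducible components, and each of these steps can raise the degree to a power. We avoid the first loss by projecting only once, at the end. We avoid the second by describing components only locally, which costs a factor independent of the degree.

\subsection{Local equations for components}

\begin{definition}
Let $b\geq1$. A closed subset of $\Af^m$ is \emph{$b$-closed} if it is the zero set of polynomials of degree at most $b$. A \emph{$b$-piece} is a non-empty irreducible open subset of a $b$-closed set.
\end{definition}

By \ref{bezout}(1), a $b$-closed set has degree at most $b^m$, and so does the closure of a $b$-piece. To find local equations, we compare an upper and a lower bound for Hilbert functions, in the manner of Chardin and Philippon \cite{CP}.

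\begin{fact}[Chardin \cite{Cha}]\label{chardin}
On an irreducible closed set $Y\subseteq\Af^m$ of dimension $r$, the polynomial functions of degree at most $t$ form a space of dimension at most $\binom{t+r}{r}\deg Y$.
\end{fact}

The lower bound comes from the B\'ezoutian, as in Scheja and Storch \cite{SS}.

\begin{lemma}\label{span}
Let $L$ be a field, and let $f_1,\dots,f_c\in L[y_1,\dots,y_c]$ have degree at most $b$. Let $\m$ be a maximal ideal which is minimal over $(f)$. Then $A=L[y]_\m/(f)$ is spanned over $L$ by the monomials of degree at most $c(b-1)$.
\end{lemma}

\begin{proof}
Extend scalars to an algebraic closure of $L$. Then $A$ becomes the product of the local rings of $L[y]/(f)$ at finitely many isolated zeros. Write
$$
f_i(y)-f_i(z)=\sum_j\beta_{ij}(y,z)(y_j-z_j),\qquad\deg\beta_{ij}\leq b-1,
$$
and let $\beta=\det(\beta_{ij})\in A\otimes A$. By Cramer's rule, $(y_j-z_j)\beta=0$ for all $j$. So the map $\Theta:\mathrm{Hom}_L(A,L)\to A$ given by $\lambda\mapsto(\mathrm{id}\otimes\lambda)(\beta)$ is $A$-linear.

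Every non-zero submodule of $\mathrm{Hom}_L(A,L)$ contains the evaluation at one of the zeros $\zeta$. Its image $\beta(y,\zeta)$ generates the socle of the local ring at $\zeta$ (\cite{SS}, \cite[\S2.3]{BH}), and so it is non-zero. Hence $\Theta$ is injective, and therefore bijective. Its values are represented by polynomials of degree at most $c(b-1)$.
\end{proof}

\begin{lemma}\label{component}
Let $Y$ be a component of a $b$-closed subset of $\Af^m$. There is a polynomial $h_Y$ of degree at most $m^3b$ such that $Y\cap\{h_Y\neq0\}$ is an $m^3b$-piece.
\end{lemma}

\begin{proof}
Let $r=\dim Y$ and $c=m-r$. If $c=0$, take $h_Y=1$. Otherwise, $Y$ is a component of the zero set of $c$ general linear combinations $f_1,\dots,f_c$ of the given equations. Choose linear coordinates $x_1,\dots,x_r,y_1,\dots,y_c$ such that $k(Y)$ is separable of degree $\deg Y$ over $L=k(x)$. Let $t=m^2b$, and let $I_t$ be the space of polynomials of degree at most $t$ that vanish on $Y$.

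We claim that the vectors $(\partial g/\partial y_j)_j$, for $g\in I_t$, span $k(Y)^c$. Otherwise, some non-zero $\xi\in k(Y)^c$ is orthogonal to all of them, and the homomorphism of $L$-algebras
$$
\theta:L[y]\to k(Y)[\varepsilon]/(\varepsilon^2),\qquad y\mapsto y+\varepsilon\xi,
$$
kills $I_t$. By separability, some polynomial vanishing on $Y$ has non-zero image under $\theta$. Since $\theta$ is surjective modulo $\varepsilon$, it is therefore surjective.

As $f_i\in I_t$, the map $\theta$ factors through the local ring of $L[y]/(f)$ at the generic point of $Y$. By \ref{span}, there are $2\deg Y$ monomials in $y$ of degree at most $u=c(b-1)$ whose images are independent over $L$. Multiply them by the monomials in $x$ of degree at most $t-u$. The products have degree at most $t$ and are independent over $k$ modulo $I_t$. By \ref{chardin},
$$
2\binom{t-u+r}{r}\leq\binom{t+r}{r}.
$$
But $t\geq2ru$, so
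$$
\binom{t-u+r}{r}\Big/\binom{t+r}{r}=\prod_{i=1}^r\Bigl(1-\frac{u}{t+i}\Bigr)\geq1-\frac{ru}{t+1}>\frac12.
$$
This contradiction proves the claim.

Choose $g_1,\dots,g_c\in I_t$ such that $h_Y=\det(\partial g_i/\partial y_j)$ does not vanish identically on $Y$. Where $h_Y\neq0$, the zero set of the $g_i$ is smooth of dimension $r$. Hence $Y\cap\{h_Y\neq0\}$ is open in that zero set.
\end{proof}

\begin{proposition}\label{pieces}
Let $b^*=m^{3(m+1)}b$. Every $b$-closed subset of $\Af^m$ is a union of at most $(2b^*)^{3m^3}$ sets, each of which is a $b^*$-piece.
\end{proposition}

\begin{proof}
Given a $b$-closed set $V$, record the pieces $Y\cap\{h_Y\neq0\}$ for all its components $Y$. Define the \emph{successors} of $V$ to be the $m^3b$-closed sets
$$
V_a=V\cap\bigcap_{Y:\,h_Y(a)=0}\{h_Y=0\},\qquad a\in V.
$$
Suppose that $a\in V$ lies in no recorded piece. Then $h_Y(a)=0$ for every component $Y$ through $a$, so the local dimension of $V_a$ at $a$ is smaller than that of $V$.

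Repeat the construction for the successors. The pieces recorded in generations $0,\dots,m$ then cover $V$, and they are $b^*$-pieces. Each set that occurs has at most $(b^*)^m$ components and, by \ref{bezout}(3), at most $(2b^*)^{m(m+1)}$ successors. The number of pieces is thus at most $2(2b^*)^{m^2(m+1)}(b^*)^m\leq(2b^*)^{3m^3}$.
\end{proof}

By the Nullstellensatz, these pieces also cover the points over any extension of $k$.

\subsection{The decomposition}

\begin{theorem}\label{decomp}
There is an absolute constant $c$ with the following property. Let $\sigma$ be an automorphism of $k$, and let $W\subseteq\Af^n\times\Af^n$ be $e$-closed. There are H-direct sets $C_i\subseteq W$ with
$$
\sum_i\deg C_i\leq(2e)^{cn^{11}}
$$
such that every solution of $W$, in any difference field extension of $(k,\sigma)$, lies on some $C_i$.
\end{theorem}

\begin{proof}
Fix once and for all a covering as in \ref{pieces} for each $b$ and each $b$-closed set, and for each of its pieces a $b^*$-closed set in which that piece is open.

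Let $(a,\sigma a)$ be a solution. For $1\leq j\leq4n+3$, we choose a piece $P_j\subseteq(\Af^n)^{j+1}$ containing $(a,\sigma a,\dots,\sigma^ja)$, and write $V_j$ for its associated closed set. We take $P_1$ from the covering of $W$, and $P_{j+1}$ from the covering of
$$
(V_j\times\Af^n)\cap(\Af^n\times V_j^\sigma).
$$
Let $Y_j$ be the closure of $P_j$. The set $P_j\times\Af^n$ is open in $V_j\times\Af^n$ and meets the irreducible set $Y_{j+1}$. The same holds for $\Af^n\times P_j^\sigma$ in $\Af^n\times V_j^\sigma$. Hence
\begin{equation}\label{nest}
Y_{j+1}\subseteq(Y_j\times\Af^n)\cap(\Af^n\times Y_j^\sigma).
\end{equation}

Number the factors of $(\Af^n)^{j+1}$ from $0$ to $j$. For $0\leq i<j$, project $Y_j$ to the factors $i$ and $i+1$, take the closure, and conjugate by $\sigma^{-i}$. Call the result $Z_{j,i}$. It is irreducible and contains $(a,\sigma a)$. By \eqref{nest}, both $Z_{j+1,i}$ and $Z_{j+1,i+1}$ are contained in $Z_{j,i}$.

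The sets $Z_l=Z_{2l+1,l}$, for $0\leq l\leq2n+1$, thus form a descending chain of irreducible closed subsets of $W$. So $Z_{l+1}=Z_l$ for some $l\leq2n$. Call this set $C$, and let $X$ and $X'$ be the closures of its projections. Since $C=Z_{2l+3,l+1}$, the projections of $Y_{2l+3}$ to the factors $l+1$ and $l+2$ have closures $X^{\sigma^{l+1}}$ and $(X')^{\sigma^{l+1}}$. The inclusion $Z_{2l+3,l}\subseteq Z_l=C$ therefore gives $X^\sigma\subseteq X'$, and the inclusion $Z_{2l+3,l+2}\subseteq Z_l=C$ gives $X'\subseteq X^\sigma$. Hence $C$ is H-direct.

It remains to count. All ambient dimensions are at most $m=8n^2$. All the $P_j$ are therefore $b$-pieces for
$$
b=m^{3(m+1)(4n+3)}e=(2e)^{O(n^4)}.
$$
As $a$ varies, there are at most $(2b)^{3m^3(4n+3)}=(2e)^{O(n^{11})}$ possible sequences $(P_j)$. Each of them determines $C$, if we take the least $l$, and $\deg C\leq b^m$ by \ref{bezout}(2).
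\end{proof}

\begin{corollary}
If $(k,\sigma)$ is existentially closed and $W$ is $e$-closed, then the Zariski closure of $\{a\in k^n:(a,\sigma a)\in W\}$ has degree at most $(2e)^{cn^{11}}$. In particular, if this set is finite, it has at most $(2e)^{cn^{11}}$ elements.
\end{corollary}

\begin{proof}
Over an existentially closed field, the solutions of an H-direct set are Zariski dense in it \cite{CH}. So the closure in question is the union of the bases of the $C_i$.
\end{proof}

\section{Fields with powers of Frobenius}\label{s:appl}

We return to characteristic $p$ and $\sigma=\varphi_q$.

\subsection{Existence of solutions}

\begin{corollary}\label{axiomH}
Let $C$ be H-direct of degree at most $E$, with base of dimension $d$. Let $g$ be a polynomial of degree $t$ that does not vanish identically on $C$. If
$$
q>50dE^6+2tE^2,
$$
then $C$ has a solution at which $g\neq0$. If $\dim C=d$, it has an isolated one.
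\end{corollary}

\begin{proof}
If $d=0$, then $C$ consists of a single solution. Suppose that $\dim C=d\geq1$. By \ref{main}, \ref{trivial} and \eqref{degs}, the number of isolated solutions with $g\neq0$ is at least
$$
q^d\Bigl(\frac1E-\frac{2E^2}{q^{1/2}}-\frac{25dE^5+tE}{q}\Bigr).
$$
Each subtracted term is smaller than $1/(2E)$, so this number is positive.

Suppose that $\dim C>d\geq1$. A general hyperplane section of $C$ is irreducible by Bertini's theorem \cite[Th\'eor\`eme~6.3]{Jou}, has degree at most $E$, and is not contained in $\{g=0\}$. It is H-direct with the same base, because the general fibres of both projections of $C$ have positive dimension. We conclude by induction on $\dim C$.
\end{proof}

\begin{remark}
The axioms of ACFA say that the field is algebraically closed and inversive, and that every H-direct set has a solution. Thus \ref{axiomH} proves again Hrushovski's theorem that each axiom holds in $(k,\varphi_q)$ for all large $q$. It also shows that the threshold for $q$ in the form of that theorem used in \cite[\S4]{Tom} can be taken to be $50dE^6+1$, where $d$ and $E$ bound the dimensions and degrees of the H-direct fibres concerned.
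\end{remark}

\subsection{Arbitrary systems}

Inequations and equations of higher order reduce to the following setting by adding unknowns.

\begin{theorem}\label{systems}
There is an absolute constant $c'$ with the following property. Let $W\subseteq\Af^n\times\Af^n$ be $e$-closed, let $B=(2e)^{c'n^{11}}$, and let $q>B$.
\begin{enumerate}
\item If $W$ has a solution in some difference field extension of $(k,\varphi_q)$, then it has one in $k$.
\item If the number $N$ of solutions in $k$ is finite and non-zero, then
$$
|N-\mu q^r|\leq Bq^{r-1/2}
$$
for an integer $0\leq r\leq n$ and a positive rational number $\mu$ with numerator and denominator at most $B$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take distinct $C_i$ as in \ref{decomp}, and let $B_0$ be the sum of their degrees. Under the hypothesis of (1) there is at least one $C_i$, and \ref{axiomH} applies to it.

In (2), each $C_i$ has the same dimension as its base. Otherwise it would have infinitely many parallel H-direct hyperplane sections, each containing a solution. Let $r$ be the largest of these dimensions. If $r=0$, take $\mu=N$. If $r\geq1$, let $\mu=\sum\delta_i/\iota_i$, summed over the $C_i$ of dimension $r$. The $\iota_i$ are powers of $p$, so by \eqref{degs} the numerator and denominator of $\mu$ are at most $B_0^2$.

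All the solutions are isolated. By \ref{trivial}, the $C_i$ of smaller dimension and the pairwise intersections of the others contain at most $(B_0+B_0^2)q^{r-1}$ solutions, counted with repetition. Now sum \ref{main} over the $C_i$ of dimension $r$.
\end{proof}

\subsection{Periodic points}

Fakhruddin \cite{Fak} deduced the density of periodic points over $\bar{\F}_p$ from Hrushovski's theorem. The same argument now bounds the period by a polynomial in the degree of the hypersurface to be avoided.

\begin{corollary}
Let $X\subseteq\Af^n$ be geometrically irreducible of dimension $d\geq1$ over $\F_{q_0}$. Let $\psi$ be a dominant rational self-map of $X$ over $\F_{q_0}$ whose graph has closure of degree $E$. Let $g$ be a polynomial of degree $t$ over $\F_{q_0}$ such that $X_g=X\cap\{g\neq0\}$ is non-empty and $\psi$ is regular on it. Then $X_g(\bar{\F}_p)$ contains a periodic orbit of $\psi$ of length at most
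$$
E\,q_0^d\,(50dE^6+2tE^2)^d.
$$
\end{corollary}

\begin{proof}
Let $q$ be the least power of $q_0$ exceeding $50dE^6+2tE^2$, and let $C$ be the closure of the graph. Consider the points $a\in X_g$ for which $(a,\varphi_q(a))$ is an isolated solution of $C$. By \ref{axiomH} and \ref{trivial}, they form a non-empty set with at most $Eq^d$ elements. This set is permuted by $\varphi_q$, and $\psi$ agrees with $\varphi_q$ on it.
\end{proof}

\end{document}
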